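\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\hG}{\widehat G}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pq}{\preceq}

\begin{document}

\title[Vanishing of the positive Hofer norm in a ball]
{Hamiltonian diffeomorphisms of a ball with vanishing positive Hofer norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

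\begin{abstract}
We construct, in every ball of $\R^{2n}$, a nontrivial Hamiltonian diffeomorphism which is generated by compactly supported Hamiltonians of mean zero and arbitrarily small positive Hofer length. The one-sided Hofer seminorms are therefore degenerate on the kernel of the Calabi homomorphism of $\R^{2n}$, which answers a question of McDuff. Since the construction is local, it applies to every symplectic manifold. On any closed one, we deduce that the positive seminorm vanishes on a nonempty $C^\infty$-open set, and that each Hamiltonian diffeomorphism is the product of one with no positive norm and one with no negative norm.

\medskip
Nous construisons, dans toute boule de $\R^{2n}$, un diff\'eomorphisme hamiltonien non trivial qui est engendr\'e par des hamiltoniens \`a support compact, de moyenne nulle et de longueur de Hofer positive arbitrairement petite. Ceci r\'epond \`a une question de McDuff. Sur toute vari\'et\'e symplectique ferm\'ee, il s'ensuit que la partie positive de la norme de Hofer s'annule sur un ouvert non vide pour la topologie $C^\infty$.
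\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a symplectic manifold. A compactly supported function $H\in C^\infty([0,1]\times X)$ has a flow $\phi^t_H$, determined by $i_{X_H}\omega=-dH_t$. We write $G(X)$ for the group of time-one maps, and $\Ham(M)$ for this group when $X=M$ is closed. The Hofer length \cite{ho} of the flow is the sum of its positive and negative lengths,
$$
\|H\|^+=\int_0^1\max H_t\,dt,\qquad \|H\|^-=-\int_0^1\min H_t\,dt ,
$$
where on a closed manifold each $H_t$ is normalized to have mean zero. The infimum of the sum, over all $H$ with $\phi^1_H=\phi$, is the Hofer norm of $\phi$. It is positive unless $\phi=\id$ \cite{ho,lm}.

\begin{Definition}
The {\em positive and negative Hofer seminorms} are
$$
\rho^\pm(\phi)=\inf\{\|H\|^\pm \mid \phi^1_H=\phi\}.
$$
\end{Definition}

If $X$ is open, a nonpositive Hamiltonian has no positive length for a trivial reason. For exact $X$ one excludes this by passing to the kernel $G_0(X)$ of the Calabi homomorphism, $\Cal(\phi^1_H)=\int_0^1\int_X H_t\,dt$, where we integrate against the symplectic volume.

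A standard way to prove that a path is length minimizing is to treat its two halves separately. The following criterion of Kerman and Lalonde, which builds on work of Polterovich \cite{po} and Schwarz \cite{sc}, is an example.

\begin{Theorem}(\cite{kl})\label{kl}
Let $M$ be closed and symplectically aspherical, and let $H$ be normalized. Suppose that every $H_t$ attains its maximum at the point $P$, that the linearized flow at $P$ fixes no nonzero vector for $0<t\le 1$, and that no contractible $1$-periodic orbit has larger action than $P$. Then $\rho^+(\phi^1_H)=\|H\|^+$.
\end{Theorem}

Results of this kind suggest that $\rho^+$ alone might detect every $\phi\neq\id$. McDuff raised this question for closed manifolds in \cite{mc1,mc2}. She also pointed out that the answer was unknown for $G_0(\R^{2n})$ \cite[Remark 1.3]{mc1}, although $\rho^++\rho^-$ is a norm there by the work of Viterbo \cite{vi}. We show that nondegeneracy fails inside every ball.

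\begin{Theorem}\label{main1}
Let $B\subset\R^{2n}$ be an open ball, $n\ge1$. There is a diffeomorphism $\phi\neq\id$ in $G_0(B)$ with the following property. For every $\delta>0$ one has $\phi=\phi^1_H$ for a Hamiltonian $H$, compactly supported in $B$, such that $\int_B H_t=0$ for all $t$ and $\|H\|^+\le\delta$.
\end{Theorem}

We stress that $\phi$ is smooth and independent of $\delta$. It was known that $\rho^+$ satisfies no energy-capacity inequality \cite{mc1}, by an adaptation of the construction of Eliashberg and Polterovich \cite{ep1}. That statement allows the diffeomorphism to change with $\delta$.

Theorem \ref{main1} will follow from a more precise statement, which is better suited to an induction on the dimension.

\begin{Theorem}\label{main-general}
For every open ball $B\subset\R^{2n}$ there are a nonempty open set $W\subset B$ and an element $\Theta\in G_0(B)$, equal to the identity on $W$, such that
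$$
\rho^+(c^{-1}\Theta)=0
$$
for every commutator $c$ of two elements of $G(W)$. Here $\rho^+$ is computed with Hamiltonians supported in $B$.
\end{Theorem}

By Darboux's theorem these examples can be placed in any symplectic manifold, with no assumption on its topology or on the class of its symplectic form.

\begin{Corollary}\label{cor}
Let $\mathcal G$ be $G_0(\R^{2n})$, or $\Ham(M)$ for a closed connected symplectic manifold $M$. Every nonempty open set contains the support of some $\phi\in\mathcal G$ with $\phi\ne\id$ and $\rho^+(\phi)=0$. Moreover, every element of $\mathcal G$ is a product $\phi_+\phi_-$ of two elements of $\mathcal G$ with $\rho^+(\phi_+)=\rho^-(\phi_-)=0$.
\end{Corollary}

On a closed manifold, the vanishing can be made stable under perturbation.

\begin{Theorem}\label{main2}
Let $M$ be a closed connected symplectic manifold. There is a Hamiltonian $K$ such that
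\begin{enumerate}
\item $\rho^+(\phi^1_H)=0$ for all $H$ in a $C^\infty$-neighborhood of $K$;
\item for each $\psi\in\Ham(M)$, one has $\rho^+\big(\psi(\phi^1_K)^l\big)=0$ for all large $l$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
A normalized Hamiltonian with no positive length is zero. Hence there is an open set of Hamiltonians whose time-one maps are reached by no path that minimizes the positive Hofer length. In particular, no criterion like Theorem \ref{kl} applies to any path ending at one of these maps.
\end{Remark}

\begin{Remark}
If $M$ is weakly exact or is $\C P^n$, then $\rho^++\rho^-$ is a norm \cite[Theorem 1.2]{mc1}. The condition $\rho^+(\psi^{-1}\phi)=0$ then defines a bi-invariant partial order on $\Ham(M)$. Theorem \ref{main2} shows that this order has dominant elements, in the sense of \cite{ep2}. We do not settle the other Euclidean question in \cite[Remark 1.3]{mc1}, whether the Hofer norm equals $\rho^++\rho^-$.
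\end{Remark}

Let us describe the proof of Theorem \ref{main-general} in dimension two. Take a Hamiltonian whose graph is a cone, cut it along thin radial walls, and use its own flow to stack the pieces. This compares a wide cone with a thin and tall one of the same volume. The comparison has enough slack to absorb a commutator, and $m$ cones absorb $m$ commutators. Cones are not smooth, but their corners can be removed at the price of a number of commutators which does not depend on $m$. Two copies of the construction, suitably placed, then pay for each other.

The main difficulty lies at the outer edge of the support. A smooth Hamiltonian vanishes there to infinite order, so it can absorb nothing. Proposition \ref{prop:rim} carries the errors made near this edge, along the flow, into a region that the second copy can cover. Higher dimensions are reached by a suspension.

Several of our tools are borrowed. Lemma \ref{lem:stack} is the algebraic form of Sikorav's trick \cite{si}, and the double commutator in Section \ref{sec:high} comes from \cite{ep1}. Lemma \ref{lem:fold} is a version of the embeddings of Traynor \cite{tr} and Schlenk \cite{sl}. The earlier work closest in spirit is that of Edtmair \cite{ed}, who uses Banyaga's theorem to fill four-dimensional regions under the graph of a Hamiltonian with no loss of volume. An embedding of that kind does not by itself produce a Hamiltonian path, and we do not use his results.

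\subsection{Organization of the paper}
Section \ref{sec:order} introduces the order relation with which we work. The inequality for cones is proved in Section \ref{sec:cone}, and corners are treated in Section \ref{sec:tame}. Section \ref{sec:proof} contains the proof of Theorem \ref{main-general}, from which the other results are derived in Section \ref{sec:cons}. The proof of Lemma \ref{lem:fold} is left to the Appendix.

\section{The one-sided order on the Hofer completion}\label{sec:order}

On $\C$ we use the coordinates $s=\pi|z|^2$ and $\theta\in\R/\Z$, so that $\omega=ds\wedge d\theta$, and we set $D(a)=\{s<a\}$. An {\em annulus} is a product $I\times\R/\Z$, where $I$ is a bounded open interval, with the form $dp\wedge d\theta$. In this section $X$ is a ball or an annulus.

\subsection{The completion}
Let $\hG(X)$ be the completion of $G(X)$ for Hofer's metric. It is a group, to which $\rho^+$ and $\Cal$ extend continuously. For $U\subset X$ open, $\hG(U)$ denotes the closure of $G(U)$ in $\hG(X)$. Elements associated with disjoint open sets commute.

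\begin{Definition}
For $x,y\in\hG(X)$, we write $x\pq_\delta y$ if $\rho^+(y^{-1}x)\le\delta$, and $x\pq y$ if this holds with $\delta=0$.
\end{Definition}

The seminorm $\rho^+$ is subadditive and invariant under conjugation. These relations are therefore closed, and invariant under left and right multiplication. They can be chained and multiplied together, and the errors then add.

A continuous Hamiltonian $H$ with compact support defines an element $e(H)=\lim\phi^1_{H_j}$ of $\hG(X)$, where the $H_j$ are smooth and converge uniformly to $H$. The following facts are obtained by approximation.

\begin{enumerate}
\item If $H\le K+\delta$, then $e(H)\pq_\delta e(K)$. Indeed, in the smooth case $(\phi^t_K)^{-1}\phi^t_H$ is generated by $(H_t-K_t)\circ\phi^t_K$.
\item If $H$ and $K$ have disjoint supports, or if both are functions of $p$ (or of $s$) alone, then $e(H+K)=e(H)e(K)$.
\item Let $H$ be a function of $p$ (or of $s$) which is smooth on a rotation invariant open set $U$. Then $e(H)$ acts by conjugation on $\hG(U)$ in the same way as the time-one map of $H|_U$.
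\end{enumerate}

We shall transport relations by symplectic embeddings, by multiplying $\omega$ and all Hamiltonians by a positive constant, and by lifting to finite covers of an annulus. Each operation induces a homomorphism of completions, and changes $\delta$ and $\Cal$ by constant factors only. An example is the rescaling of $H(p)$ to $\eps H(p/\eps)$, which preserves slopes.

\subsection{Commutators}
Put $[x,y]=xyx^{-1}y^{-1}$, and let $C_k(U)$ be the set of products of $k$ commutators of elements of $\hG(U)$. It is invariant under conjugation in $\hG(U)$. If $U_1,\dots,U_r$ are pairwise disjoint, then
\begin{equation}\label{parallel}
C_k(U_1)\cdots C_k(U_r)\subset C_k(U_1\cup\dots\cup U_r).
\end{equation}

We use two classical facts. The first is Banyaga's theorem \cite{ba}: $G_0(X)$ is simple, hence perfect, for $X$ open, connected and exact, and so is $\Ham(M)$ for $M$ closed and connected. The second is a consequence of Moser's argument, which we call {\em transitivity}. Two area-preserving embeddings of a finite disjoint union of closed discs, into a surface $U$ diffeomorphic to an open disc, differ by an element of $G(U)$.

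\begin{Lemma}\label{lem:stack}
Let $y,h_0,\dots,h_{N-1}$ be pairwise commuting elements of a group, and suppose that $gh_ig^{-1}=h_{i+1}$ for $i<N-1$. Then $h_0^N=h_0\cdots h_{N-1}[\psi,g^{-1}]$, where $\psi=\prod_{i\ge1}h_i^{\,i-N}$. Moreover, $yh_0^Ng^{-1}$ is conjugate to $yh_0\cdots h_{N-1}g^{-1}$.
\end{Lemma}

\begin{proof}
Since $g^{-1}\psi^{-1}g=\prod_i h_i^{N-1-i}$, we have $[\psi,g^{-1}]=h_0^{N-1}\prod_{i\ge1}h_i^{-1}$. This is the first assertion. For the second, conjugate $yh_0\cdots h_{N-1}g^{-1}$ by $\psi$.
\end{proof}

In $\hG(X)$ it follows that $yh_0\cdots h_{N-1}\pq g$ implies $yh_0^N\pq g$. We refer to this step as {\em stacking}.

\subsection{Folding a disc into a sector}
Let $\Sigma=\{z\ne0,\ |\theta|<1/40\}$.

\begin{Lemma}\label{lem:fold}
Given $b,\delta>0$, there is a Hamiltonian isotopy $f^t$ of $\C$, starting at the identity, such that for $s(z)\le b$ and $t\in[0,1]$:
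\begin{enumerate}
\item $s(f^t(z))\le 20\,s(z)+\delta$;
\item $f^1(z)\in\Sigma$;
\item if $\operatorname{Re}f^t(z)\le0$, then $s(f^t(z))\le 2b+\delta$.
\end{enumerate}
\end{Lemma}

The map $(s,\theta)\mapsto(s/20,20\theta+1/2)$ identifies $\Sigma$ with a half-strip. Hence, for $b<\ell$ and $\delta>0$, the closed disc of area $b$ has a symplectic embedding $f$ into the rectangle $(0,\ell)\times(0,1)$, with first coordinate $x$, such that
\begin{equation}\label{rect}
x(f(z))\le s(z)+\delta .
\end{equation}

\section{Comparing a cone with a commutator}\label{sec:cone}

In this section we work in $\hG(D(3))$. Let $K_a=\max(a-s,0)$ be the cone over $D(a)$, so that $\int K_a=a^2/2$. Set
$$
W=\{|\theta-1/2|<1/40,\ 1/4<s<1\},\qquad \kappa=400^2 .
$$

\begin{Proposition}\label{prop:cone}
For $a\in[1,2]$ and every $c\in C_1(W)$,
$$
e(\kappa K_{a/400}-K_a)\pq c .
$$
\end{Proposition}

\begin{proof}
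Put $g=e(K_a/20)$. On $\hG(D(a))$ it acts as a rotation of order $20$, and $g^{20}=e(K_a)$ acts trivially. Let $Y=\{|\theta-1/2|\le1/8,\ s\ge1/4\}$.

Fix a small $\delta>0$, and let $A=K_{a/20-\delta}$. Take the isotopy of Lemma \ref{lem:fold} with $b=a/20-\delta$. By (1) and (3), the support of $A$ stays in $D(a)\setminus Y$ throughout the isotopy. Cutting off the generating Hamiltonian, we obtain $F\in G(D(a)\setminus Y)$ which agrees with $f^1$ on this support.

The function $A\circ F^{-1}$ is supported in $\Sigma$, and is at most $K_a/20$ by (1). Its $20$ rotated copies have disjoint supports, so their sum is at most $K_a/20$ as well. Stacking gives
\begin{equation}\label{J}
J:=F\,e(20A)\,F^{-1}\pq g .
\end{equation}

Next we write $cg^2$ as a product of two conjugates of $g$. For $x\in\hG(W)$ let $x_i=g^ixg^{-i}$. For $-2\le i\le1$, these elements belong to four disjoint rotated copies of $W$, all contained in $Y$. If $c=[y,x]$, put
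$$
\psi=(x^{-1})_{-1}\,y_0,\qquad \psi'=x_{-2}\,(y^{-1})_{-1}.
$$
Then
\begin{align*}
\psi g\psi^{-1}g^{-1}&=(x^{-1})_{-1}\,(yx)_0\,(y^{-1})_1,\\
g\psi'g\psi'^{-1}g^{-2}&=x_{-1}\,(y^{-1}x^{-1})_0\,y_1 .
\end{align*}
Multiplying, we find $cg^2=(\psi g\psi^{-1})(\psi'g\psi'^{-1})$.

Both $\psi$ and $\psi'$ commute with $J$, because $\Sigma\cap Y=\emptyset$. By \eqref{J}, each of the $20$ factors of
$$
c\,e(K_a)=(\psi g\psi^{-1})(\psi'g\psi'^{-1})\,g^{18}
$$
lies above $J$. Hence $F\,e(400A)\,F^{-1}\pq c\,e(K_a)$. Now $F$ commutes with $c$ and with $e(K_a)$, so it may be dropped. Letting $\delta\to0$, we get
$$
e(400K_{a/20})\pq c\,e(K_a).
$$
The case $c=1$, rescaled by $1/20$, reads $e(400K_{a/400})\pq e(K_{a/20})$. Raising it to the power $400$ and combining it with the last display proves the proposition.
\end{proof}

\section{Tame elements}\label{sec:tame}

The left side of Proposition \ref{prop:cone} has a convex corner along $s=a/400$ and a concave corner along $s=a$. We shall trade both for smooth elements, in the following sense.

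\begin{Definition}\label{def:tame}
An element $\xi\in\hG(X)$ is {\em $k$-tame over} $U\subset X$ if there is a $\zeta\in G(U)$, with $\Cal\zeta=\Cal\xi$, such that for every $\delta>0$ some $L\in C_k(U)$ satisfies $\zeta L\pq_\delta\xi$. It is {\em tame over} $U$ if this holds for some $k$.
\end{Definition}

Thus $L$ may depend on $\delta$, while $\zeta$ and $k$ may not. A product of elements tame over $U$ is tame over $U$. By \eqref{parallel}, a product of elements which are $k$-tame over pairwise disjoint sets is $k$-tame over the union.

\subsection{Convex corners}

\begin{Lemma}\label{lem:valley}
Let $\A$ be an annulus containing $S=\{p=0\}$. Let $V=\chi(p)\max(p,0)$, where $\chi$ is smooth, compactly supported, and equal to $1$ near $0$. Then $e(V)\in G(\A)\,C_k(\A)$ for some $k$. In particular, $e(V)$ is tame over $\A$.
\end{Lemma}

\begin{proof}
Consider smooth time-dependent Hamiltonians $H$ with compact support in $\A$ which vanish on $S$. Let $H^+$ equal $H$ for $p\ge0$, and $0$ for $p\le0$. Write $H\#K=H_t+K_t\circ(\phi^t_H)^{-1}$ and $\bar H=-H_t\circ\phi^t_H$. We claim that
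\begin{equation}\label{plus}
\begin{gathered}
e(H^+)e(K^+)=e\big((H\#K)^+\big),\qquad e(H^+)^{-1}=e(\bar H^+),\\
e(H^+)e(K^+)e(H^+)^{-1}=e\big((K\circ(\phi^1_H)^{-1})^+\big).
\end{gathered}
\end{equation}
Approximate $H^+$ by $H_\eta=\mu(p/\eta)H$, where $\mu=0$ on $(-\infty,0]$ and $\mu=1$ on $[1,\infty)$. Along the flow of $H_\eta$ we have $|\dot p|\le C|p|$, with $C$ independent of $\eta$. So an orbit in $\{p>0\}$ either is an orbit of $H$, or stays within distance $O(\eta)$ of $S$, where all the Hamiltonians involved are $O(\eta)$. Hence $H_\eta\#K_\eta$ converges uniformly to $(H\#K)^+$. The other two formulas follow in the same way.

Let $PSL_2(\R)$ act on $\R/\Z$, and choose two hyperbolic elements $u_1,u_2$ with different axes. The map $(a_1,a_2)\mapsto[a_1,u_1][a_2,u_2]$ is a submersion at $(1,1)$, because the images of $1-\operatorname{Ad}u_1$ and $1-\operatorname{Ad}u_2$ are distinct planes in the Lie algebra. Thus, for a large integer $r$, there are smooth paths $a_i(t)$, $0\le t\le1$, starting at $1$, such that $[a_1(t),u_1][a_2(t),u_2]$ is the rotation generated by $p/r$ in time $t$.

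Join each $u_i$ to $1$ by a path. The cotangent lifts of our four paths are generated by Hamiltonians which are linear in $p$. Cut these off away from $S$ and apply \eqref{plus}. We obtain $e(H^+)\in C_2(\A)$ for a Hamiltonian $H$ which equals $p/r$ near $S$. The function $(\chi p/r)\#\bar H$ vanishes near $S$, so its truncation is smooth. Therefore $e(V/r)\,e(H^+)^{-1}\in G(\A)$, and we may take $k=2r$.
\end{proof}

\subsection{Cells}
By a {\em cell} we mean a rectangle $(0,\ell)\times(0,1)$ together with a function $F(x)$ of the first coordinate which is smooth, positive and decreasing on $[0,\ell]$. The next lemma replaces a cell by a smooth rotation invariant Hamiltonian on an annulus.

\begin{Lemma}\label{lem:cell}
Given a cell, let $\A=(0,3\ell)\times\R/\Z$. There are an integer $k$ and a smooth compactly supported function $P(p)$ on $\A$, with $\int P=\int F$, such that the following holds. For every $\delta>0$ there are a closed disc $\Delta\subset\A$, a continuous function $A$ supported in $\Delta$, a symplectic embedding $f$ of $\Delta$ into the rectangle, and an element $L\in C_k(\A)$, for which
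$$
A\circ f^{-1}\le F\qquad\text{and}\qquad e(P)L\pq_\delta e(A).
$$
\end{Lemma}

\begin{proof}
Embed $D(2\ell)$ in $\A$. On this disc let $\tilde F$ equal $F(s)$ for $s<\ell$, and $0$ for $s\ge\ell$. We use the coordinate $q=\ell-s$. Choose a cutoff $\chi(q)$, supported in $|q|\le\ell/2$ and equal to $1$ near $0$, and put $V=\chi\max(q,0)$. Choose also an even bump function $\beta(q)$, supported in $|q|\le3\ell/4$, with $\beta''(0)<0$ and $\beta'<0$ on $(0,3\ell/4)$. For an integer $d\ge|F'(\ell)|$ and a constant $C$, write
$$
\tilde F=F_0+dV+Q,\qquad Q=\chi\tilde F-dV+C\beta .
$$
The function $F_0$ is smooth. The derivative of $\chi\tilde F-dV$ at $q=0^+$ is nonpositive. Hence, for $C$ large, $Q$ is a nonincreasing function of $|q|$ on each side of $q=0$. We also require $C\beta\ge dV$.

Slit each of the two annuli $\{0<\pm q<\ell\}$ along $\theta=0$. This gives two rectangles, with first coordinate $|q|$. On two discs of area $7\ell/8$, consider the smooth compactly supported functions $z\mapsto Q(\pm s(z))$, with one-sided values at $z=0$. Transplant them to the rectangles by embeddings as in \eqref{rect}, and call the sum $Q_\delta$. Since $Q$ is monotone on each side, we can arrange that $Q_\delta\le Q+\delta$. The function $Q_\delta$ is smooth, has the same integral as $Q$, and vanishes on $\{|q|\le\eta\}$ for some small $\eta>0$. By transitivity, the elements $e(Q_\delta)$ for different $\delta$ are conjugate in $G(\A)$. So they differ from a fixed one by a single commutator.

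Let $\mu(s)\in[0,1]$ be continuous, with $\mu=1$ for $s\le\ell-\eta$ and $\mu=0$ for $s\ge\ell-\eta/2$. The continuous function $Q'=\mu\tilde F-F_0-dV$ equals $Q$ for $|q|\ge\eta$. For $|q|\le\eta$ it is at least $C\beta-dV\ge0$. Hence $Q_\delta\le Q'+\delta$, and
$$
e(F_0)\,e(V)^d\,e(Q_\delta)\pq_\delta e(\mu\tilde F).
$$
By Lemma \ref{lem:valley}, the left side lies in $\zeta\,C_{k'}(\A)$, where $\zeta\in G(\A)$ and $k'$ do not depend on $\delta$, and $\Cal\zeta=\int F$. Take any $P$ with this integral. By Banyaga's theorem, $e(P)^{-1}\zeta$ is a product of commutators. So the left side has the form $e(P)L$ with $L\in C_k(\A)$, for a fixed $k$.

Finally, let $\Delta=\{s\le\ell-\eta/2\}$ and $A=\max(\mu\tilde F-\delta,0)$. Then $e(P)L\pq_{2\delta}e(A)$. An embedding $f$ as in \eqref{rect}, with a sufficiently small error, satisfies $A\circ f^{-1}\le F$.
\end{proof}

\subsection{Concave corners}
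The point of the following result is that the commutators are confined to one half of the annulus, although the Hamiltonian is rotation invariant.

\begin{Proposition}\label{prop:rim}
There are an annulus $\A$, an even integer $T_*>0$, and a continuous compactly supported function $R(p)$ on $\A$, with the following properties. The function $R$ is smooth for $p\ne0$, it equals $R(0)-|p|/T_*$ near $0$, and $e(R)$ is tame over $\{|\theta|<1/4\}$.
\end{Proposition}

\begin{proof}
We choose $R$ so that its support is tiled by rescaled copies of only two cells.

\medskip\noindent
{\em Step 1: the function $R$.} Let $\lambda=19/20$ and $u_j=\lambda^j$. Let $T_j$ be the least multiple of $10$ greater than $\lambda^{-j}j^{-2}$. We consider indices $j\ge j_0$, where $j_0$ is so large that $1.04\le T_{j+1}/T_j\le1.06$. Put
$$
n_j=T_{j+1}-T_j,\qquad N_j=T_j-n_j .
$$
Fix a smooth function $\beta\colon[\lambda,1]\to[1,2]$ which equals $2$ near $\lambda$ and $1$ near $1$. The formula
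$$
T(u)=N_j+n_j\,\beta(u/u_j),\qquad u_{j+1}\le u\le u_j,
$$
defines a smooth function on $(0,u_{j_0}]$, with $T(u_j)=T_j$. The numbers $w_j=\int_{u_{j+1}}^{u_j}T\,du$ are comparable to $j^{-2}$, so $p_\infty=\sum w_j$ is finite. Define $R$ by
$$
R(p)=u\quad\text{when}\quad|p|=\int_u^{u_{j_0}}T ,
$$
and by $R(p)=0$ when $|p|\ge p_\infty$. Let $\A=\{|p|<p_\infty+1\}$ and $T_*=T_{j_0}$.

For $p>0$ we have $d/dp=-(uT)^{-1}u\,d/du$. Moreover $(u\,d/du)^lT=O(T)$ for each $l$. By induction, the $l$-th derivative of $R$ is $O(u(uT)^{-l})=O(\lambda^jj^{2l})$ where $u_{j+1}\le R\le u_j$. Hence $R$ is smooth at $\pm p_\infty$.

\medskip\noindent
{\em Step 2: the cells.} A {\em level} is one of the two components of a set $\{u_{j+1}<R<u_j\}$. It has area $w_j$. Both components are treated alike, and we denote either by the index $j$. On a level we use the coordinates $u=R$ and $\tau=\pm T(u)\theta$, with $\tau$ taken modulo $T(u)$. The sign is chosen so that the time-one map of $R$ is $\tau\mapsto\tau+1$. The area element is $du\,d\tau$.

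Up to a set of measure zero, the level is the disjoint union of the regions
\begin{align*}
\Gamma_i&=\{i<\tau<i+1\}, &&0\le i<N_j,\\
\Gamma'_i&=\{-(i+1)\beta(u/u_j)<\tau<-i\beta(u/u_j)\}, &&0\le i<n_j .
\end{align*}
Put $v=u/u_j\in(\lambda,1)$, and parametrize the $\tau$-intervals linearly by $\tau'\in(0,1)$. On $\Gamma_i$ the area element is $u_j\,dv\,d\tau'$, on $\Gamma'_i$ it is $u_j\beta(v)\,dv\,d\tau'$, and on both $R=u_jv$. So each $\Gamma_i$, with the function $R$, is a copy of one fixed cell, rescaled by $u_j$. Each $\Gamma_i'$ is such a copy of a second fixed cell. The regions $\Gamma_0$ and $\Gamma'_i$ lie in the rectangle
$$
Q_j=(\text{the level})\cap\{|\theta|<1/4\},
$$
because $2n_j/T_j\le0.12$.

Apply Lemma \ref{lem:cell} to the two fixed cells, with an error $\delta'$ to be chosen later. Transplant the resulting functions $A\circ f^{-1}$ to the regions $\Gamma_i$ and $\Gamma_i'$ of all levels with $j\le j_1$, using translates in $\tau$ for the $\Gamma_i$. The sum of all these functions is at most $R$.

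On level $j$, let $h_j$ be the element of $\hG(\A)$ defined by the function on $\Gamma_0$. Let $y_j$ be the element defined by the sum of the functions on the $\Gamma'_i$. Conjugation by $e(R)$ takes the element associated with $\Gamma_i$ to the one associated with $\Gamma_{i+1}$. Stacking, one level at a time, gives
\begin{equation}\label{stacked}
\prod_{j\le j_1}h_j^{N_j}y_j\pq e(R).
\end{equation}
The $j$-th factor belongs to $\hG(Q_j)$.

\medskip\noindent
{\em Step 3: making the factors smooth.} Fix a symplectic embedding of $[0,0.4]\times\R/\Z$ into $(0,1)\times(-1/4,1/4)$. After rescaling $p$ by $w_j$, we may regard its image as a subset of $Q_j$.

Consider either the first cell with $\nu=N_j/10$, or the second cell with $\nu=n_j$. Take the $\nu$-fold cover of the annulus of Lemma \ref{lem:cell}, and rescale it by $u_j$. Its area is three times the total area of $\nu$ of the corresponding regions. By our bounds on $T_{j+1}/T_j$, this area equals $rw_j$ for some $r\in[0.1,0.4]$. We identify the cover with the part $(0,r)\times\R/\Z$ of the annulus embedded in $Q_j$.

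The relation of Lemma \ref{lem:cell} lifts to
\begin{equation}\label{lifted}
e(\Phi)\,L\pq_{u_j\delta'}g_1\cdots g_\nu,\qquad L\in C_k(Q_j).
\end{equation}
Here $\Phi$ is the lift of $u_jP$, and the $g_i$ are $\nu$ disjointly supported copies of the rescaled element $e(A)$. We write $\Phi_j$ for this function in the case of the first cell, and $\Phi'_j$ in the case of the second. These functions do not depend on $\delta'$. Their derivatives of order $l$ are $O(u_jw_j^{-l})=O(\lambda^jj^{2l})$.

For the second cell, transitivity shows that $y_j$ is conjugate to $g_1\cdots g_\nu$ by an element of $G(Q_j)$. For the first cell, it shows that $h_j$ is conjugate to $g_1$, and that some element of $G(Q_j)$ conjugates $g_i$ to $g_{i+1}$ for all $i<\nu$. By Lemma \ref{lem:stack}, $h_j^\nu$ differs from $g_1\cdots g_\nu$ by two commutators in $\hG(Q_j)$. Since $N_j=10\nu$, it now follows from \eqref{lifted} that
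\begin{equation}\label{level}
e(\Phi_j)^{10}e(\Phi'_j)\,L_j\pq_{11u_j\delta'}h_j^{N_j}y_j,\qquad L_j\in C_{k'}(Q_j),
\end{equation}
where $k'$ depends neither on $j$ nor on $\delta'$. Also, $10\int\Phi_j+\int\Phi'_j$ is the integral of $R$ over the level.

\medskip\noindent
{\em Step 4: conclusion.} By the derivative bounds, the sums of the $\Phi_j$ and of the $\Phi'_j$, over all levels, are smooth functions. They have compact support in $U=\A\cap\{|\theta|<1/4\}$. Let
$$
\zeta=e\Big(\sum\Phi_j\Big)^{10}e\Big(\sum\Phi'_j\Big)\in G(U).
$$
Then $\Cal\zeta=\int R$. Given $\delta$, choose $j_1$ so large that omitting the levels with $j>j_1$ moves $\zeta$ by less than $\delta/2$ in Hofer's metric. Then choose $\delta'$ so that the errors in \eqref{level} add up to less than $\delta/2$. The $Q_j$ are disjoint, so \eqref{parallel}, \eqref{stacked} and \eqref{level} give $\zeta L\pq_\delta e(R)$ with $L\in C_{k'}(U)$.
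\end{proof}

\section{Proof of Theorem \ref{main-general}}\label{sec:proof}

By rescaling, it is enough to prove the theorem for one ball in each dimension. In every dimension, the last step is the following exchange of errors between two conjugate copies.

\begin{Lemma}\label{lem:exchange}
Let $W$ and $U$ be open subsets of a ball $B$, let $\zeta\in G_0(B)$ be the identity on $W$, and let $\sigma\in G(B)$. Assume that
\begin{enumerate}
\item there is a $k$ such that, for every $\delta>0$, some $L\in C_k(U)$ satisfies $\zeta L\pq_\delta x$ for all $x\in C_{k+1}(W)$;
\item $\sigma(U)\cup\sigma^{-1}(U)\subset W$, and $\sigma$ is the identity on a nonempty open set $W_1\subset W$.
\end{enumerate}
Then $W_1$ and $\Theta=\zeta\,\sigma\zeta\sigma^{-1}$ satisfy the conclusion of Theorem \ref{main-general}.
\end{Lemma}

\begin{proof}
Clearly $\Cal\Theta=0$, and $\Theta$ is the identity on $W_1$. Let $c\in C_1(W)$. Both $L'=\sigma L\sigma^{-1}$ and $\sigma^{-1}L\sigma$ belong to $C_k(W)$. Taking $x=cL'$ in (1) gives
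$$
\zeta\pq_\delta cL'L^{-1}.
$$
Taking $x=\sigma^{-1}L\sigma$, and conjugating by $\sigma$, gives
$$
\sigma\zeta\sigma^{-1}\pq_\delta LL'^{-1}.
$$
The product of these relations is $\Theta\pq_{2\delta}c$. Neither side depends on $\delta$, so $\Theta\pq c$.
\end{proof}

\subsection{Dimension two}
Let $B=D(3)$, and let $W$ be as in Section \ref{sec:cone}. The set
$$
\{s\le1/300\}\cup\{\theta=0,\ s\le1\}\cup\{s=1,\ |\theta|\le1/4\}
$$
lies in the interior $U$ of a closed topological disc with smooth boundary, which has area less than $1/100$ and misses $\overline W$. The area of $W$ is $3/80$. So $W$ contains a closed disc of the same area as $U$, and another closed disc disjoint from it. By transitivity, some $\sigma\in G(B)$ exchanges the first of these with $\overline U$ and fixes the second pointwise. This gives condition (2) of Lemma \ref{lem:exchange}.

For an integer $m$, choose distinct numbers $a_1,\dots,a_m$ slightly larger than $1$, and put
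$$
H=\sum_{i=1}^m\big(\kappa K_{a_i/400}-K_{a_i}\big).
$$
Then $\int H=0$. By Proposition \ref{prop:cone}, $e(H)\pq x$ for all $x\in C_m(W)$.

Let $R$ be the function of Proposition \ref{prop:rim}, and $V$ a function as in Lemma \ref{lem:valley}. Set
$$
R_i=\eps R\big((s-a_i)/\eps\big),\qquad V_i=\eps V\big((a_i/400-s)/\eps\big).
$$
For $\eps$ small, the $2m$ rescaled annuli are disjoint from each other and from $W$. Those of the $V_i$ lie in $U$, and so do the halves $\{|\theta|<1/4\}$ of those of the $R_i$. Comparing slopes, we see that
$$
H_0=H-\sum_{i=1}^m\Big(\frac{T_*}{2}R_i+\kappa V_i\Big)
$$
is smooth.

The elements $e(R_i)^{T_*/2}$ and $e(V_i)^\kappa$ are $k$-tame over pairwise disjoint subsets of $U$. The number $k$ depends only on $R$ and $V$, {\em and not on $m$}. Their product $e(H-H_0)$ is therefore $k$-tame over $U$. Let $\zeta_0\in G(U)$ be the element provided by Definition \ref{def:tame}, and put $\zeta=e(H_0)\zeta_0$. Then $\Cal\zeta=0$. On $W$, the function $H_0$ is linear in $s$ with integer slope, so $\zeta$ is the identity there. For each $\delta$ there is an $L\in C_k(U)$ with $\zeta L\pq_\delta e(H)$.

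Taking $m=k+1$ gives condition (1) of Lemma \ref{lem:exchange}. This proves the theorem for $n=1$.

\subsection{Higher dimensions}\label{sec:high}
Suppose that $W$ and $\Theta$ satisfy the theorem for a ball $B\subset\C^n$ centered at the origin. We work in a large ball $B'\subset\C^n\times\C$, with coordinates $(z,w)$, and now put $s=\pi|w|^2$. The ball $B'$ is to contain $B\times D(3)$ and the isotopy constructed in Step 4, which is independent of $\delta$.

\medskip\noindent
{\em Step 1: suspension.} A smooth family $H^s$ of Hamiltonians on $B$ defines a Hamiltonian on $B\times\C$. Its flow preserves $s$, acts on $z$ by the flow of $H^s$, and rotates $w$ by an angle proportional to
$$
\int_0^1(\partial_sH^s_t)(\phi^t_{H^s}(z))\,dt .
$$
This integral is the value, at $\phi^1_{H^s}(z)$, of the compactly supported Hamiltonian that generates the path $s\mapsto\phi^1_{H^s}$. Hence the time-one map on $B\times\C$ depends only on the family $\phi^1_{H^s}$, and it does so multiplicatively.

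For $a\in[1,2]$, choose a smooth function $\lambda_a\colon[0,a)\to(0,1]$ which equals $1$ on $[0,1/2]$ and equals $a-s$ near $a$. For a Hamiltonian $H$ on $B$, put
$$
H^a_t(z,w)=\lambda_a(s)\,H_t\big(z/\sqrt{\lambda_a(s)}\big)\quad\text{for }s<a,
$$
and $H^a_t=0$ for $s\ge a$. This function is continuous, and smooth away from the circle $Z_a=\{z=0,\ s=a\}$. It is approximated by $\mu_\eps(s)H^a$, where $\mu_\eps=1$ for $s\le a-\eps$ and $\mu_\eps=0$ for $s\ge a-\eps/2$.

We claim that $\phi^1_H\mapsto(\phi^1_H)^a:=e(H^a)$ is a well-defined homomorphism $G(B)\to\hG(B')$. The functions $(\mu_\eps H^a)\#(\mu_\eps K^a)$ and $(H\#K)^a$ agree for $s\le a-\eps$, and are $O(\eps)$ elsewhere. So it is enough to check that $e(H^a)=1$ when $\phi^1_H=\id$. In that case, replace $\lambda_a$ by a smooth positive function which is at most $2\eps$ and agrees with $\lambda_a$ for $s\ge a-\eps$. This does not alter the family of time-one maps of $\mu_\eps H^a$. The new Hamiltonian is $O(\eps)$, which proves the claim.

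This homomorphism preserves the relation $\pq$, since $\|H^a\|^+\le\|H\|^+$. It multiplies $\Cal$ by a constant. Over $D(1/2)$, the element $\phi^a$ acts as $\phi\times\id$.

\medskip\noindent
{\em Step 2: absorbing a commutator.} Choose a nontrivial commutator $u$ in $G(W)$, and a ball $W_0\subset W$ which $u$ displaces. Put $W'=W_0\times D(1/2)$ and $v=u^a$. The inverse of $u$ is also a commutator, so $\Theta^a\pq v$ and $\Theta^a\pq v^{-1}$.

For $x,y\in\hG(W')$, the element $vx^{-1}v^{-1}$ commutes with $x$ and $y$. Hence
$$
[x,y]=[[x,v],y]=(xvx^{-1})\,v^{-1}\,(yvy^{-1})\,\big((yx)v^{-1}(yx)^{-1}\big).
$$
Since $\Theta$ is the identity on $W$, the element $\Theta^a$ commutes with $x$ and $y$. So each of the four factors lies above $\Theta^a$, and
\begin{equation}\label{four}
(\Theta^4)^a\pq c\qquad\text{for all }c\in C_1(W').
\end{equation}

\medskip\noindent
{\em Step 3: removing the singular circle.} By Banyaga's theorem, we can write $\Theta^4=\prod_{i=1}^k[\phi^1_{H_i},\phi^1_{K_i}]$ in $G(B)$. Let $\chi(s)$ equal $1$ near $a$, and be supported in a short interval around $a$. Put
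$$
L_a=\prod_{i=1}^k\big[e(\chi H_i^a),e(\chi K_i^a)\big],\qquad \zeta_a=(\Theta^4)^aL_a^{-1}.
$$
Then $L_a\in C_k(U_a)$, for a neighborhood $U_a$ of $Z_a$ which can be made as small as we wish.

Multiply by $\mu_\eps$ every Hamiltonian in the word that defines $\zeta_a$. The resulting family of time-one maps is trivial where $\chi=1$, and so it is independent of $\eps$ once $\eps$ is small. Therefore $\zeta_a$ is smooth. It belongs to $G_0(B')$ and is the identity on $W'$. By \eqref{four}, $\zeta_a\pq cL_a^{-1}$ for all $c\in C_1(W')$.

Let $U$ be any neighborhood of $Z=Z_1$ disjoint from $W'$. Choose $k+1$ distinct values of $a$ close to $1$, with pairwise disjoint sets $U_a\subset U$. Multiply the corresponding relations. The $L_a$ commute with each other and with $\hG(W')$, and their product $L$ lies in $C_k(U)$ by \eqref{parallel}. With $\zeta=\prod\zeta_a$, we obtain $\zeta L\pq x$ for all $x\in C_{k+1}(W')$. This is condition (1) of Lemma \ref{lem:exchange}.

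\medskip\noindent
{\em Step 4: the exchange.} A unitary isotopy carries $Z$ to the circle $t\mapsto(re^{2\pi it},0)$ in the $(z_1,w)$-plane, where $\pi r^2=1$. Deform it through the embedded circles
$$
t\mapsto(r_1e^{2\pi it},r_2e^{2\pi iNt}),\qquad r_1^2+Nr_2^2=r^2,\quad r_1>0 .
$$
For $N$ large, we reach a circle of arbitrarily small diameter. Translate it to a circle $Z'\subset W'$.

All these circles bound the same symplectic area. The contraction of $\omega$ with the velocity of the isotopy is thus exact on each of them. So the isotopy extends to a Hamiltonian one, supported in any given neighborhood of its two-dimensional track $\Gamma$. Let $\sigma_0$ denote the time-one map.

The ambient dimension is at least four, so the circles $Z'\pm b$ lie in $W'\setminus\Gamma$ for a generic small vector $b$. Choose $\tau\in G(W')$ which is the translation by $b$ on $Z'\cup(Z'-b)$. We may assume that the support of $\sigma_0$ misses $Z'\pm b$, and also some point of $W'$ outside the support of $\tau$.

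The map $\sigma=\sigma_0^{-1}\tau\sigma_0$ is the identity near that point, and $\sigma^{\pm1}(Z)=Z'\pm b\subset W'$. Hence condition (2) of Lemma \ref{lem:exchange} holds for a sufficiently small neighborhood $U$ of $Z$. Applying Step 3 to this $U$ completes the induction, and the proof of Theorem \ref{main-general}.

\section{The proofs of Theorem \ref{main1}, Corollary \ref{cor} and Theorem \ref{main2}}\label{sec:cons}

\subsection{Proof of Theorem \ref{main1}}
Apply Theorem \ref{main-general} to a ball $B_0$ with closure in $B$, and let $c$ be a nontrivial commutator in $G(W)$. Both $\Theta$ and $c^{-1}\Theta$ lie in $G_0(B_0)$ and have $\rho^+=0$. At least one of them is not the identity, and we call it $\phi$.

It remains to normalize the Hamiltonians. Let $H$ generate $\phi$, with support in $B_0$ and $\|H\|^+\le\delta$, and put $m(t)=\int H_t$. Then $\int_0^1m=0$ and $m(t)\le\operatorname{vol}(B_0)\max H_t$. Hence $\int_0^1|m|\le2\delta\operatorname{vol}(B_0)$. Fix a function $b\ge0$ of integral one, with compact support in $B\setminus\overline{B_0}$. The Hamiltonian $H_t-m(t)b$ has mean zero at each time, and it still generates $\phi$. Its positive length is at most $\delta(1+2\operatorname{vol}(B_0)\max b)$.

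\subsection{Proof of Corollary \ref{cor}}
The first assertion is Theorem \ref{main1} in a Darboux ball. The set $\mathcal N=\{\rho^+=0\}\subset\mathcal G$ is a semigroup which is invariant under conjugation. Thus $\mathcal N\mathcal N^{-1}=\mathcal N^{-1}\mathcal N$, and this set is a normal subgroup. It is nontrivial, so it equals $\mathcal G$ by Banyaga's theorem. Finally, $\mathcal N^{-1}=\{\rho^-=0\}$.

\subsection{Proof of Theorem \ref{main2}}
We write $x\pq y$ in $\Ham(M)$ when $\rho^+(y^{-1}x)=0$. Place $W$ and $\Theta$ in a Darboux ball. The Hamiltonians that generate $c^{-1}\Theta$ in this ball have total integral zero, so normalizing them on $M$ does not change their positive length. Hence $\Theta\pq c$ in $\Ham(M)$ for every commutator $c$ in $G(W)$.

Let $\{g_j\}$ be a countable $C^0$-dense subset of $\Ham(M)$. For any $g\in\Ham(M)$, a compact subset of $g(W)$ is contained in some $g_j(W)$. So each commutator in $G(g(W))$ lies above one of the elements $g_j\Theta g_j^{-1}$. These commutators generate a nontrivial normal subgroup, which must be all of $\Ham(M)$. Hence every element of $\Ham(M)$ lies above a finite product of the $g_j\Theta g_j^{-1}$. Enumerate these products as $\Theta_1,\Theta_2,\dots$

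The sets $\{H\mid\Theta_i\pq\phi^1_H\}$ are closed, and they cover the Fr\'echet space $C^\infty([0,1]\times M)$. By Baire's theorem one of them, with index $i$, has an interior point $H_0$. Put $\phi=(\phi^1_{H_0})^{-1}\Theta_i$. Since $H_0\#H$ depends continuously on $H$, there is a neighborhood $\mathcal O$ of $0$ such that
\begin{equation}\label{dominant}
\phi\pq\phi^1_H\qquad\text{for all }H\in\mathcal O .
\end{equation}
Let $K$ be any Hamiltonian that generates $\phi$.

If $H$ is close to $K$, then $K\#\bar H\in\mathcal O$. So \eqref{dominant} gives $\phi\pq\phi(\phi^1_H)^{-1}$, that is, $\rho^+(\phi^1_H)=0$. This proves (1).

Given $\psi$, cut a path ending at $\psi^{-1}$ into $l$ pieces of equal duration. For $l$ large, each piece is generated in unit time by an element of $\mathcal O$. Multiplying $l$ instances of \eqref{dominant} gives $\phi^l\pq\psi^{-1}$, which is (2).

\section{Appendix: Proof of Lemma \ref{lem:fold}}

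Fix a small $\eta>0$. Choose a smooth odd function $\gamma\colon\R\to\R$, with $\gamma(\theta+1)=\gamma(\theta)+1$, such that on $[0,1/2]$:
\begin{enumerate}
\item $\gamma$ is convex and $\gamma'\ge1/20$;
\item $\gamma'\ge1/\eta$ wherever $\gamma\ge1/40$.
\end{enumerate}
For instance, smooth the corner of the piecewise linear function which has slope $1/20$ on $[0,1/2-\eta/4]$ and then rises linearly to $\gamma(1/2)=1/2$.

Put $\gamma_t=(1-t)\id+t\gamma$, and define
$$
h_t(s,\theta)=\big(s/\gamma_t'(\theta),\ \gamma_t(\theta)\big).
$$
This is a Hamiltonian isotopy of $\C\setminus\{0\}$, generated by functions which are linear in $s$. It has the following three properties.

First, $\gamma'_t\ge1/20$, so $h_t$ multiplies $s$ by at most $20$. Second, by (2), $h_1$ maps the punctured disc $\{0<s\le b\}$ into $\Sigma\cup\{s\le b\eta\}$. Third, suppose that $|\theta|\le1/2$ and $|\gamma_t(\theta)|\ge1/4$. By convexity $\gamma'_t(\theta)\ge\gamma_t(\theta)/\theta\ge1/2$, so $h_t$ multiplies $s$ by at most $2$ at such a point.

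Now cut off the generating Hamiltonian very close to the origin, so that the isotopy extends smoothly to $\C$. This changes it only on a disc whose image stays in $\{s\le b\eta\}$. Then follow the isotopy by a translation in the direction of the positive real axis. A translation of length $O(\sqrt{b\eta})$ carries $\{s\le b\eta\}$ into $\Sigma$. It also maps $\Sigma$ into itself, and it does not decrease real parts. For $\eta$ sufficiently small, the concatenated isotopy, smoothly reparametrized, has the three required properties.

\end{document}
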